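# From total positivity to canonical bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dual canonical basis defines a homeomorphism from the totally nonnegative part of any partial flag manifold of simply laced type onto the polytope whose lattice points index the canonical basis. For the full flag manifold we compute the inverse map, and the exponential asymptotics of the canonical basis, by a recursion which involves only generalized minors.

## 1

Totally positive flags and canonical basis vectors are parametrized by the same formulas, read once in the semifield $\mathbf R_{>0}$ and once in the tropical semifield [L90], [L94]. Our aim is to turn this analogy into a map. In no.4 we show that a dual canonical basis vector of large degree is concentrated near a single totally nonnegative flag, and that this gives a homeomorphism between the set of such flags and the polytope which indexes the basis. Some consequences are stated in no.5.

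In [L21, no.12] Lusztig describes the lattice points of this polytope in terms of total positivity. In [L21, no.5, A4] he proposes to obtain the basis itself in such terms, and he does so in type $A_2$. In no.6 and no.7 we prove asymptotic statements of this kind for all simply laced types. The formulas involve neither quantum groups nor intersection cohomology, although the proofs use known results of both theories. We do not obtain the basis exactly, and we do not decide the conjectures of [L21].

The proofs are in the Appendix.

## 2

Let $I$ be a simply laced Dynkin graph, with Weyl group $W$, simple roots $\alpha_i$ and fundamental weights $\omega_i$. We normalize the invariant form by $(\alpha_i,\alpha_i)=2$. Let $G$ be the simply connected complex group, with a pinning $(T,B^\pm,x_i,y_i)$. Let $U$ be the unipotent radical of $B^-$ and $U_{>0}$ its totally positive part.

Fix a reduced expression $w_0=s_{i_1}\cdots s_{i_\nu}$. Set $w_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=w_{k-1}\alpha_{i_k}$. For $\mathbf c\in\mathbf R^\nu$ let
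$$\mathrm{wt}(\mathbf c)=\sum_kc_k\beta_k,\qquad F_k(\mathbf c)=-\sum_{l\le k}c_l\,(w_k\omega_{i_k},\beta_l).$$
The coefficient of $c_k$ in $F_k$ is $1$, so the $F_k$ are coordinates on $\mathbf Z^\nu$. We set
$$\Gamma=\{r\in\mathbf Z^\nu;\ \mathrm{wt}(r)=0,\ F_k(r)\le0\text{ for all }k\},\qquad |r|=-\sum_kF_k(r).$$
We call $|r|$ the depth of $r$. Only finitely many elements of $\Gamma$ have a given depth.

One passes to other reduced expressions by transpositions and by the tropical braid moves
$$(a,b,c)\mapsto(b+c-\min(a,c),\ \min(a,c),\ a+b-\min(a,c)).$$
Let $\varepsilon_i(\mathbf c)$ be the first coordinate of $\mathbf c$ after passing to an expression which begins with $s_i$. For a dominant $\lambda=\sum\lambda_i\omega_i$ we set
$$P_\lambda=\{\mathbf c\in\mathbf R_{\ge0}^\nu;\ \varepsilon_i(\mathbf c)\le\lambda_i\text{ for all }i\}.$$
For integral $\lambda$, the lattice points of $P_\lambda$ form the set $U''_{\mathbf N,\lambda}$ of [L21, no.12].

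## 3

Let $V_\lambda$ be the irreducible representation with highest weight vector $\eta=\eta_\lambda$. We imbed $V_\lambda^*$ in $O[U]$ by sending $f$ to the function $u\mapsto f(u\eta)$. Then $V_\lambda^*V_{\lambda'}^*=V_{\lambda+\lambda'}^*$. Let $(b_{\mathbf c})_{\mathbf c\in\mathbf N^\nu}$ be the dual canonical basis of $O[U]$, with Lusztig's parametrization. Of the two conventions for it (left and right) we take the one for which (a) holds. The following facts are known.

(a) *The $b_{\mathbf c}$ with $\mathbf c\in P_\lambda$ form the basis of $V_\lambda^*$ dual to the canonical basis $(b^{\mathbf c})$ of $V_\lambda$. In the latter basis the matrices of $x_i(t),y_i(t)$ have entries in $\mathbf N[t]$.*

(b) *We have $b_{\mathbf c}b_{\mathbf c'}\in b_{\mathbf c+\mathbf c'}+\sum_{r\in\Gamma-\{0\}}\mathbf N\,b_{\mathbf c+\mathbf c'+r}$.*

For (a), and for the positivity of the product and the coproduct, see [L90], [L94]. For the leading term in (b), see [C03], [Ki12]. The restriction $r\in\Gamma$ comes from MV polytopes [TW16], [BKK21]. Namely, $F_k(\mathbf c)$ is the maximum of $-(w_k\omega_{i_k},\beta)$ over the degrees $\beta\in\sum\mathbf N\alpha_i$ in the variable $u'$ which occur in $b_{\mathbf c}(uu')$. By positivity, a degree which occurs in a constituent of a product occurs in the product.

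By (a) and (b), the homogeneous piecewise linear functions $\varepsilon_i$ are subadditive on $\mathbf R_{\ge0}^\nu$. Hence $P_\lambda$ is a rational convex polytope for integral $\lambda$.

## 4

Fix a dominant integral weight $\lambda\ne0$ and write $P=P_\lambda$. Let $\mathcal P\subset\mathbf P(V_\lambda)$ be the $G$-orbit of the line through $\eta$. Let $\mathcal P_{\ge0}$ be its totally nonnegative part, that is, the closure of the image of $U_{>0}\eta$.

Choose $p\in V_\lambda^*$ whose coefficients in the dual canonical basis are all $>0$, and write
$$p^n=\sum_{\mathbf c\in nP\cap\mathbf Z^\nu}\gamma_n(\mathbf c)\,b_{\mathbf c}.$$
For example, $p(\xi)$ can be the coefficient of $\eta$ in $u^+\xi$, where $u^+$ is a totally positive element of the unipotent radical of $B^+$. Then $\gamma_n(\mathbf c)$ is the coefficient of $\eta_{n\lambda}$ in $u^+b^{\mathbf c}$. As a function of $u^+$, it determines the canonical basis vector $b^{\mathbf c}\in V_{n\lambda}$. If one takes the element $u(1)$ of [L21, no.8], no choice is involved.

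The functions
$$\varphi_{n,\mathbf c}=\gamma_n(\mathbf c)\,b_{\mathbf c}/p^n$$
are continuous and $\ge0$ on $\mathcal P_{\ge0}$, and for fixed $n$ their sum is $1$. For $G=SL_2$ and $\lambda=\omega_1$ they are the Bernstein polynomials on an interval. Our main result is the following.

(a) *The limit*
$$\mu(x)=\lim_{n\to\infty}\sum_{\mathbf c}\frac{\mathbf c}{n}\,\varphi_{n,\mathbf c}(x)$$
*exists uniformly in $x$, and $\mu:\mathcal P_{\ge0}\to P_\lambda$ is a homeomorphism.*

(b) *For any $\epsilon>0$ there is $\kappa>0$ such that, for large $n$, we have $\varphi_{n,\mathbf c}(x)\le e^{-\kappa n}$ whenever $\|\mathbf c/n-\mu(x)\|\ge\epsilon$. On the other hand, $\max_x\varphi_{n,\mathbf c}(x)\ge e^{-o(n)}$ uniformly in $\mathbf c$.*

(c) *There is a continuous concave function $H:P\to\mathbf R$ such that $\frac1n\log\gamma_n(\mathbf c)-H(\mathbf c/n)\to0$ uniformly in $\mathbf c$.*

Thus the points where $b_{\mathbf c}/p^n$ is maximal tend to $\mu^{-1}(m)$ when $n\to\infty$ and $\mathbf c/n\to m$. In particular, a change of reduced expression changes $\mu$ only by the tropical braid moves. The proof is given in A1–A6.

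## 5

The map $\mu$ is compatible with the stratification and with the torus action (see A6).

(a) *The zero set in $\mathcal P_{\ge0}$ of any $\varphi_{n,\mathbf c}$ is carried by $\mu$ onto a union of faces of $P_\lambda$. The same holds for the intersection of $\mathcal P_{\ge0}$ with any projected Richardson variety.*

(b) *The composition $\mathrm{wt}\circ\mu$ is the algebraic moment map $\sum_{\mathbf c}\mathrm{wt}(\mathbf c)\varphi_{1,\mathbf c}$. Hence every nonempty fibre of this map on $\mathcal P_{\ge0}$ is homeomorphic to a convex polytope.*

For a toric variety with its monomial basis, the sum in 4(a) is independent of $n$, and 4(a) is the classical theorem on the moment map [F93, 4.2]. That $\mathcal P_{\ge0}$ is a ball, and in fact a regular CW complex, was proved by Galashin, Karp and Lam [GKL19], [GKL22]. Their methods do not identify it with $P_\lambda$. Toric degenerations give continuous surjections from the complex flag manifold to polytopes of this kind [HK15], and they attach unions of faces to Richardson varieties [MG08].

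Our proof borrows three ideas. Laws of large numbers for rings with a positive basis go back to Vershik and Kerov [VK81]. The convex functions of A1 are analogous to the Chebyshev transform of [WN14]. Inequalities between values are converted into inequalities between coefficients by Krivine's theorem [Kr64]. The main new step is the construction of a tangent vector in A4.

## 6

Let $d_k,d'_k\in\{0,1\}^\nu$ be the characteristic vectors of $\{l\le k;\ i_l=i_k\}$ and $\{l>k;\ i_l=i_k\}$. We set
$$D_k=b_{d_k},\qquad D'_k=b_{d'_k},\qquad\Delta_k=b_{d_k+d'_k}.$$
These are generalized minors [Ki12], [GLS13]. With $\omega=\omega_{i_k}$, they are the matrix coefficients of $u\in U$ between extremal vectors of $V_\omega$: respectively from weight $\omega$ to $w_k\omega$, from $w_k\omega$ to $w_0\omega$, and from $\omega$ to $w_0\omega$.

The $d_k$ form a basis of $\mathbf Z^\nu$. For $r=\sum r^ld_l$ we write $D^r=\prod D_l^{r^l}$. Every element of $O[U]$ is a Laurent polynomial in the $D_l$ [BFZ05], and $D^r=b_r$ when all $r^l\ge0$ (see A7(c)). Multiplying by a large monomial and using 3(b), we obtain finite expansions
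$$D_kD'_k=\Delta_k\sum_{r\in\Gamma}f_{k,r}D^r,\qquad f_{k,0}=1.$$
These identities among minors can be computed without any knowledge of the canonical basis.

Define a skew-symmetric form by
$$\Lambda(\mathbf c,\mathbf c')=\sum_{k<l}(c_kc'_l-c_lc'_k)(\beta_k,\beta_l).$$
We say that $m\in\mathbf R_{>0}^\nu$ is *generic* if $\Lambda(r,m)\ne0$ for all $r\in\Gamma-\{0\}$. By A7(d), this excludes only countably many hyperplanes.

For generic $m$ we look for series $A_k,A'_k$ in the monomials $z^r=z_1^{r_1}\cdots z_\nu^{r_\nu}$, $r\in\Gamma-\{0\}$, such that
$$(1+A_k)(1+A'_k)=\sum_rf_{k,r}\,z^r\prod_l(1+A_l)^{r^l}.\tag{$*$}$$
We require that $A_k$ involve only terms with $\Lambda(r,m)>0$, and $A'_k$ only terms with $\Lambda(r,m)<0$. There is a unique solution, since $(*)$ expresses the terms of depth $j$ in $A_k+A'_k$ through terms of smaller depth. For $f\in O[U]$, let $\chi_m(f)$ be the series obtained by the substitution $D_k=z^{d_k}(1+A_k)$.

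We regard $\chi_m$ as a formal chart of $U$. In type $A_2$ these are the two charts of [L21] (see A10). The splitting according to sign is modelled on the wall-crossing factorizations of [KS14], [GHKK18]; we use no results from those papers.

(a) *For any $\mathbf c\in\mathbf N^\nu$ we have $\chi_m(b_{\mathbf c})\in z^{\mathbf c}+\sum_{r\in\Gamma-\{0\}}\mathbf N\,z^{\mathbf c+r}$ (a possibly infinite sum).*

(b) *For any $j$ there is $C$ with the following property. Assume that all $c_k\ge C$ and that $\Lambda(r,\mathbf c)/\Lambda(r,m)\ge C$ for all $r\in\Gamma$ with $0<|r|\le j$. Then $\chi_m(b_{\mathbf c})=z^{\mathbf c}$ modulo terms $z^{\mathbf c+r}$ with $|r|>j$.*

The proof is given in A8. The substitution defining $\chi_m$ is formally invertible. Hence (b) computes the Laurent expansion of $b_{\mathbf c}$ up to any given depth, for all $\mathbf c$ outside a neighbourhood of bounded width of finitely many hyperplanes.

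## 7

Assume now that all $\lambda_i>0$, so that $\mathcal P$ is the full flag manifold. By 6(a), the series $\chi_m(p)$ has a value in $(0,\infty]$ at each $z\in\mathbf R_{>0}^\nu$.

(a) *Let $m$ be a generic interior point of $P_\lambda$. Then*
$$H(m)=\min_{z\in\mathbf R_{>0}^\nu}\log\frac{\chi_m(p)(z)}{z^m}.$$
*If $z$ attains this minimum, then $\chi_m(f)(z)$ converges absolutely for every $f\in O[U]$. The element $u\in U$ defined by $f(u)=\chi_m(f)(z)$ satisfies $\mu(u\eta)=m$.*

The proof is given in A9. Generic points are dense, and $H$ and $\mu^{-1}$ are continuous. Hence the recursion $(*)$ determines the homeomorphism $\mu$. By the example in no.4, it also determines the exponential growth rate of the canonical basis vectors of $V_{n\lambda}$ at every totally positive $u^+$, in every direction $m\in P_\lambda$.

# Appendix

## A1

Let $P$ be a rational polytope, and let $\mathcal C$ be the semigroup of lattice points $a=(n,\mathbf c)$ of the cone over $P$. We write $a_k\to m$ if $n_k\to\infty$ and $\mathbf c_k/n_k\to m$. Let $P(m)$ be the smallest face containing $m$. The sequence is called *adapted* if all $\mathbf c_k/n_k$ lie in $P(m)$. Every $m$ has an adapted sequence.

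Suppose that $a_k\to m$ and that $(1,m)=\sum t_je_j$ is a finite sum with $e_j\in\mathcal C$, $t_j>0$. For $0<\epsilon<1$ and large $k$ we have

(a) $a_k-\sum_j\lfloor(1-\epsilon)n_kt_j\rfloor e_j\in\mathcal C$.

Indeed, a defining inequality of the cone either is an equality at $(1,m)$, hence at each $e_j$, or is strict at $(1,m)$.

For a subadditive function $h:\mathcal C\to[-\infty,0]$, let $\hat h(m)$ be the infimum of $\sum t_jh(e_j)$ over all such decompositions of $(1,m)$. The function $\hat h$ is convex, and $h(a)\ge n\hat h(\mathbf c/n)$. If $\hat h(m)$ is finite, then $\hat h$ is finite on $P(m)$ and continuous on its relative interior. Together with (a), this gives:

(b) *If $a_k\to m$, then $\limsup h(a_k)/n_k\le\hat h(m)$. If the sequence is adapted, then $h(a_k)/n_k\to\hat h(m)$.*

We return to no.4. Let $R=\bigoplus R_n$ be the real homogeneous coordinate ring of $\mathcal P$. It is generated by $R_1$ and has the basis $(b_a)_{a\in\mathcal C}$, where $b_{(n,\mathbf c)}=b_{\mathbf c}\in V_{n\lambda}^*$. Let $R^+$ be the cone spanned by this basis. We write $f\succeq g$ if $f-g\in R^+$, and we abbreviate $\gamma(a)=\gamma_n(\mathbf c)$, $\varphi_a=\varphi_{n,\mathbf c}$.

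By [L98, 3.4], for large $n$, a real point of $\mathcal P$ lies in $\mathcal P_{\ge0}$ exactly when its line in $V_{n\lambda}$ is spanned by a vector with nonnegative canonical coordinates. We can therefore identify $\mathcal P_{\ge0}$ with the compact set
$$X=\{\text{algebra homomorphisms }x:R\to\mathbf R;\ p(x)=1,\ b_a(x)\ge0\text{ for all }a\}.$$

Rescaling $p$ does not affect the $\varphi_a$ and changes $H$ by a constant. So we assume that all coefficients of $p$ are $\ge1$. Each $b_a$ occurs in a product of basis vectors of degree $1$. Hence $\gamma(a)\ge1$, and $b_a\le1$ on $X$. Evaluating at $y_{i_1}(1)\cdots y_{i_\nu}(1)$, where each $b_{\mathbf c}$ is a positive integer, we see that $\log\gamma(a)=O(n)$.

By 3(b), the functions $-\log\gamma(a)$ and $\log b_a(x)$ (for $x\in X$) are subadditive. We denote the corresponding functions $\hat h$ by $-H$ and $\ell_x$. Thus $H$ is concave, bounded and $\ge0$. Since $\varphi_a\le1$, (b) gives $H+\ell_x\le0$. Let
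$$\Sigma=\{(x,m)\in X\times P;\ H(m)+\ell_x(m)=0\}.$$
From (b) we obtain (c) below. From (a) and the continuity of the $b_{e_j}$ we obtain (d).

(c) *If $a_k\to m$ is adapted, then $(x,m)\in\Sigma$ if and only if $\varphi_{a_k}(x)\ge e^{-o(n_k)}$.*

(d) *If $a_k\to m$ and $x_k\to x$, then $\limsup n_k^{-1}\log b_{a_k}(x_k)\le\ell_x(m)$.*

We shall show that $\Sigma$ is the graph of a homeomorphism.

## A2

We recall Krivine's theorem [Kr64], [M08, 5.4.4]. Let $S$ be a subset of a commutative $\mathbf R$-algebra which contains $\mathbf R_{\ge0}$ and is closed under sums and products. Assume that every element of the algebra lies in $S$ after adding a constant. Then $S$ contains each element which is $>0$ at all real points at which $S$ is $\ge0$.

Since $p^n\succeq b_a$, this applies to the image of $R^+$ in $R/(p-1)$. After homogenizing, we find that if $f\in R_n$ is $>0$ on $X$, then $p^Nf\in R^+$ for large $N$.

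(a) *We have $\max_Xb_a\ge e^{-nH(\mathbf c/n)}$.*

Indeed, suppose that $A>0$ and $Ab_a<1$ on $X$. Then $p^{Nn}(p^n-Ab_a)\in R^+$ for some $N$. By induction on $j$,
$$p^{(N+j)n}\succeq A^jb_a^jp^{Nn}\succeq A^jb_{(N+j)a}.$$
Letting $j\to\infty$ gives $nH(\mathbf c/n)\ge\log A$, which proves (a).

(b) *For any $m\in P$ there is $x$ such that $(x,m)\in\Sigma$.*

Take an adapted sequence $a_k\to m$, and let $x$ be a limit point of points where $b_{a_k}$ is maximal. Since $H(\mathbf c_k/n_k)\to H(m)$, (a) and A1(d) give $\ell_x(m)\ge-H(m)$.

(c) *$H$ is continuous on $P$.*

Let $m_k\to m$. For fixed $\epsilon$ and large $k$ we have $m_k\in(1-\epsilon)m+\epsilon P$. Hence $\liminf H(m_k)\ge H(m)$.

For the opposite inequality we enlarge $P$. Let $\rho=\sum\omega_i$ and let $p'$ be the sum of the basis vectors of $V_\rho^*$. Then $P$ is a face of
$$P'=\{(t,\mathbf c);\ 0\le t\le1,\ \mathbf c\in P_{(1-t)\lambda+t\rho}\}.$$
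The expansions of the products $p^np'^{n'}$ extend $H$ to a bounded concave function $\ge0$ on $P'$. For $u\in U_{>0}$, the numbers $b_{\mathbf c}(u)/(p(u)^np'(u)^{n'})$ extend $\ell_{u\eta}$ to a function $\ell_u$ on $P'$, and again $H+\ell_u\le0$.

Let $\mathbf 1=(1,\dots,1)$. All $\varepsilon_i(\mathbf 1)$ equal $1$, so $b_{\mathbf 1}\in V^*_{\lambda+2\rho}$ defines an interior point $m_0$ of $P'$. By A7(c) we have $b_{\mathbf 1}b_{\mathbf c}=b_{\mathbf c+\mathbf 1}$. By A1(b), it follows that $\ell_u$ is affine on the segment $m^t=(1-t)m+tm_0$, $0\le t\le1$.

Choose $x$ as in (b) and let $\epsilon>0$. Let $g$ be a product of totally positive unipotent elements of $B^+$ and $B^-$, both close to $1$. By [L94, §8], $gx$ is the line through $u\eta$ for some $u\in U_{>0}$. By 3(a), applying $g$ does not decrease any coordinate of a nonnegative vector, and it multiplies the value of $p$ by at most $e^\epsilon$. Hence $\ell_u(m)\ge\ell_x(m)-\epsilon$. Therefore
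$$\limsup_{t\to0}H(m^t)\le-\ell_u(m)\le H(m)+\epsilon.$$
For fixed $t\in(0,1)$ the point $m^t$ is interior, so
$$(1-t)H(m_k)\le H((1-t)m_k+tm_0)\to H(m^t).$$
This proves (c).

Now 4(c) follows from (c), A1(b) and the inequality $\log\gamma(a)\le nH(\mathbf c/n)$. Combining 4(c) with A1(d), we obtain:

(d) *If $a_k\to m$, $x_k\to x$ and $\varphi_{a_k}(x_k)\ge e^{-o(n_k)}$, then $(x,m)\in\Sigma$.*

By (d), A1(c) and a diagonal argument, $\Sigma$ is closed.

## A3

(a) *If $(x,m)\in\Sigma$ and $(x',m)\in\Sigma$, then $x=x'$.*

Suppose that $x\ne x'$. After exchanging them if necessary, some term $y$ of $p$ satisfies $y(x)<t<y(x')$ for some $t$. Write $p^n=f+f'$, where
$$f=\sum_{j\le tn}\binom nj\,y^j(p-y)^{n-j}.$$
Both $f$ and $f'$ lie in $R^+$. By the usual estimate for binomial tails, $f(x')$ and $f'(x)$ are at most $e^{-\kappa n}$ for some $\kappa>0$. Each $b_a$ of degree $n$ has coefficient $\ge\gamma(a)/2$ in $f$ or in $f'$. Hence
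$$\min(\varphi_a(x),\varphi_a(x'))\le2e^{-\kappa n},$$
which contradicts A1(c).

## A4

Fix $x\in X$, and let $F$ be one of the $F_k$. We regard $\mathbf c\mapsto\varphi_{n,\mathbf c}(x)$ as a probability distribution, with expectation $\mathsf E_n$.

By 3(b), the sequence $\mathsf E_nF(\mathbf c)$ is subadditive. Since this holds for each $k$, the limit $\mu(x)\in P$ in 4(a) exists. Put $Z=F(\mathbf c)-nF(\mu(x))$.

For $t\ge0$ the sequence $\mathsf E_ne^{tZ}$ is submultiplicative, again by 3(b). Given $\epsilon>0$, choose $n_1$ with $\mathsf E_{n_1}Z<\epsilon n_1$, and then $t>0$ with $\mathsf E_{n_1}e^{tZ}\le e^{t\epsilon n_1}$. We obtain:

(a) *The probability that $Z\ge2\epsilon n$ is exponentially small in $n$.*

The variable $Z/n$ is bounded and its mean tends to $0$. Hence (a) implies

(b) $\mathsf E_nZ^2=o(n^2)$.

Let $I_x$ be the span of the $b_a$ which vanish at $x$. By positivity it is an ideal. We shall obtain the lower bound complementary to (a) from the following statement.

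(c) *There is a derivation $\partial:R/(p-1)\to\mathbf R$ at the point $x$ which vanishes on $I_x$ and satisfies*
$$\partial(b_a)\le\bigl(F(\mathbf c)-nF(\mu(x))\bigr)\,b_a(x)\quad\text{for all }a=(n,\mathbf c).$$

Let $L:R\to\mathbf R$ be the linear form whose value at $b_a$ is the right hand side. It vanishes on $I_x$. By 3(b),
$$L(fg)\le L(f)g(x)+f(x)L(g)\qquad(f,g\in R^+).$$
Define
$$\partial_M(f)=\frac1M\sum_{N=0}^{M-1}\bigl(L(p^Nf)-L(p^N)f(x)\bigr).$$
Then $\partial_M(1)=0$, $\partial_M(I_x)=0$, and $\partial_M\le L$ on $R^+$.

From $p^n\succeq b_a$ and (b) we get $L(p^Mb_a)=o(M)$. Hence $\partial_M((p-1)f)\to0$ for every $f$. In particular $\partial_M(p^n)\to0$. The inequalities
$$\partial_M(p^n)-L(p^n-b_a)\le\partial_M(b_a)\le L(b_a)$$
show that a subsequence of the $\partial_M$ converges pointwise. Its limit $\partial$ vanishes on $1$, on $(p-1)R$ and on $I_x$, and it satisfies the inequality in (c).

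It remains to show that $\partial$ vanishes on the square of the maximal ideal of $x$. It is enough to prove that
$$L(p^{N-j}g_1\cdots g_j)\to0\quad(N\to\infty)$$
whenever $j\ge2$, $g_1,\dots,g_j\in R_1$ and $g_1(x)=g_2(x)=0$.

Write $p=\sum p_bb$ and $g_i=\sum\psi_i(b)p_bb$, where $b$ runs over the basis of $R_1$. Choose $Y_1,\dots,Y_N$ independently in this basis, with probabilities $p_bb(x)$. Then choose $a$ with probability proportional to the value at $x$ of the $b_a$-term of $Y_1\cdots Y_N$. The law of $a$ is $\varphi_a(x)$, and the joint law is invariant under permutations of the $Y_l$. Therefore
$$L(p^{N-j}g_1\cdots g_j)=\mathsf E\bigl(Z\,\psi_1(Y_1)\cdots\psi_j(Y_j)\bigr)=\mathsf E(ZS),$$
where $S$ is the average of $\psi_1(Y_{l_1})\cdots\psi_j(Y_{l_j})$ over all tuples of distinct indices.

The variables $\psi_1(Y_l)$ and $\psi_2(Y_l)$ have mean $0$. So a pair of tuples contributes to $\mathsf E S^2$ only if the first two indices of the first tuple both occur in the second. Thus $\mathsf ES^2=O(N^{-2})$. By (b) and the Cauchy–Schwarz inequality, $\mathsf E(ZS)\to0$. This proves (c).

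## A5

For $w'\le w$ in $W$, let $\mathcal R=(B^+wB^+\cap B^-w'B^+)/B^+$, and let $Y$ be its image in $\mathcal P$.

(a) *The ideal of $\overline Y$ in $R$ is spanned by basis vectors.*

In any $V_{\lambda'}^*$, let $J$ and $J'$ be the subspaces vanishing on $\overline{B^+wB^+}/B^+$ and on $\overline{B^-w'B^+}/B^+$. Demazure modules and opposite Demazure modules are spanned by canonical basis vectors [K93]. Hence $J$ and $J'$ are spanned by dual basis vectors.

Let $\delta\in V_\rho^*$ be the coordinate of the extremal weight $w\rho$. It has no zero on $\mathcal R$. For $e$ in the enveloping algebra of $\mathrm{Lie}\,[B^+,B^+]$, the transpose of multiplication by $\delta^N$ sends $e\eta_{w(n\lambda+N\rho)}$ to $e\eta_{w(n\lambda)}$. By [K94, 8.2.2], the canonical basis elements $e$ which do not kill an extremal vector map bijectively to the canonical basis of its Demazure module. Hence, modulo $J$, multiplication by $\delta^N$ sends the basis vectors outside $J$ injectively to basis vectors outside $J$.

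Suppose that $f\in R_n$ vanishes on $Y$. The scheme-theoretic intersection of our two Schubert varieties is the reduced variety $\overline{\mathcal R}$ [B02], and the open set $\delta\ne0$ is affine. Hence $\delta^Nf\in J+J'$ for large $N$. It follows that $\delta^Nb\in J+J'$ for each basis vector $b$ occurring in $f$. So each such $b$ vanishes on $Y$, and (a) is proved.

(b) *If $(x,m)\in\Sigma$, then $m=\mu(x)$.*

Let $a_k\to m$ be adapted and let $F$ be as in A4. By A1(c) and A4(a), we have $F(m)\le F(\mu(x))$.

By the cell decomposition of $\mathcal P_{\ge0}$ (see [R06]), $x$ is the image of a totally nonnegative point of some $\mathcal R$ which maps isomorphically onto its image $Y$. By (a), the derivation $\partial$ of A4(c) is tangent to $Y$ at $x$.

Marsh and Rietsch [MR04] construct an open imbedding of a torus in $\mathcal R$ under which the positive points of the torus correspond to the totally nonnegative points of $\mathcal R$. It is given by a product $g(t)$ of factors $y_i(t_l)$ and $\dot s_i$. The canonical coordinates of $g(t)\eta_{n\lambda}$ are polynomials in $t$ with nonnegative coefficients [RW08, §6]. (Each $\dot s_i$ is applied to a vector fixed by $x_i(\mathbf C)$, and it acts on the weight components of that vector by divided powers of the lowering operator. So 3(a) applies.)

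Put $t_l=e^{\tau_l}$, and let $\tau^0$ correspond to $x$. The functions
$$h_k(\tau)=n_k^{-1}\log\bigl(\gamma(a_k)\,b_{a_k}(g(t)\eta)\bigr)$$
are convex. They are bounded above by the smooth function $h(\tau)=\log p(g(t)\eta)$, and $h_k(\tau^0)\to h(\tau^0)$ by A1(c). For any vector $\zeta$,
$$\langle dh_k(\tau^0),\zeta\rangle\le h(\tau^0+\zeta)-h_k(\tau^0).$$
Taking $\pm\zeta$ small, we deduce that $dh_k(\tau^0)\to dh(\tau^0)$.

Thus the differential of $n_k^{-1}\log(b_{a_k}/p^{n_k})$ along $Y$ at $x$ tends to $0$. In particular,
$$\frac{\partial(b_{a_k})}{n_k\,b_{a_k}(x)}\to0.$$
By A4(c), $F(m)\ge F(\mu(x))$. Since the $F_k$ are coordinates, (b) follows.

## A6

For each $x$ and $n$, some $\varphi_{n,\mathbf c}(x)$ is at least $1/\dim V_{n\lambda}$. By A2(d), there is $m$ with $(x,m)\in\Sigma$. By A5(b), $\Sigma$ is therefore the graph of $\mu$. This graph is closed, so $\mu$ is continuous. By A2(b) and A3(a), $\mu$ is bijective. Hence it is a homeomorphism.

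If the first assertion of 4(b) failed, A2(d) would give a point of $\Sigma$ outside the graph of $\mu$. The second assertion follows from A2(a) and 4(c). The uniform convergence in 4(a) follows from 4(b). This completes the proof of the statements in no.4.

We prove 5(a). Let $b$ be a basis vector of degree $j$ with $b(x)=0$. Let $m=\mu(x)$, let $m'\in P(m)$, and set $x'=\mu^{-1}(m')$. We must show that $b(x')=0$.

By A1, $\ell_x$ is finite on $P(m)$. So if $a_k\to m'$ is adapted, with $j$ dividing $n_k$, then $b_{a_k}\notin I_x$. Since $b\in I_x$, the vector $b_{a_k}$ has the same coefficient in $p^{n_k}$ as in $(p^j-b)^{n_k/j}\in R^+$. Hence
$$\varphi_{a_k}(x')\le(1-b(x'))^{n_k/j}.$$
By A1(c), $b(x')=0$. The assertion about Richardson varieties now follows from A5(a).

Finally, $\mathrm{wt}$ is additive on the constituents of a product. So $\mathsf E_n\mathrm{wt}(\mathbf c)/n$ does not depend on $n$, which proves 5(b).

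## A7

The $\mathbf Z$-span of the $b_{\mathbf c}$ is the specialization at $v=1$ of a $\mathbf Z[v,v^{-1}]$-algebra with a basis again denoted by $(b_{\mathbf c})$. Here $v^2$ is the usual quantum parameter. With the self-dual normalization of the basis, the following holds; see [L90], [C03], [Ki12], [GLS13].

(a) The structure constants lie in $\mathbf N[v,v^{-1}]$, so they have the same support as in 3(b). The coefficient of $b_{\mathbf c+\mathbf c'}$ in $b_{\mathbf c}b_{\mathbf c'}$ is $v^{\Lambda(\mathbf c,\mathbf c')}$. The map which inverts $v$ and fixes each $b_{\mathbf c}$ is an antiautomorphism.

(b) Let $e_k$ be the unit vectors of $\mathbf Z^\nu$, and let $\mathcal L=\sum\mathbf Z[v]b_{\mathbf c}$. The dual PBW monomial
$$M(\mathbf c)=v^{-\sum_{k<l}c_kc_l(\beta_k,\beta_l)}\,b_{e_1}^{c_1}\cdots b_{e_\nu}^{c_\nu}$$
lies in $b_{\mathbf c}+v\mathcal L$. The $M(\mathbf c)$ and the $b_{\mathbf c}$ with $\mathbf c$ supported in $[1,k]$ have the same span. The same is true for $[k+1,\nu]$.

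(c) Each of the following is a power of $v$ times a basis vector: $D_kb_{\mathbf c}$ for $\mathbf c$ supported in $[1,k]$; $b_{\mathbf c}D'_k$ for $\mathbf c$ supported in $[k+1,\nu]$; $\Delta_kb_{\mathbf c}$ for any $\mathbf c$.

We also need an identity.

(d) *If $\mathrm{wt}(r)=0$, then $\Lambda(d_k,r)=\Lambda(r,d'_k)=-2F_k(r)$.*

Put $\sigma_l=\sum_{j\le l}r_j\beta_j$ and $\theta_l=w_l\omega_{i_k}$. Then $\Lambda(e_l,r)=-(\beta_l,\sigma_l+\sigma_{l-1})$ and $(\theta_l+\theta_{l-1},\sigma_l-\sigma_{l-1})=0$. Hence
$$\Lambda(d_k,r)=\sum_{l\le k}(\theta_l-\theta_{l-1},\sigma_l+\sigma_{l-1})=2(\theta_k,\sigma_k)=-2F_k(r).$$
The same sum over all $l$ gives $\Lambda(d_k+d'_k,r)=0$. This proves (d).

The next statement is the triangularity property underlying [Q17]. We prove it in order to fix the signs.

(e) *We have $v^{-\Lambda(d_k,\mathbf c)}D_kb_{\mathbf c}\in b_{\mathbf c+d_k}+v\mathcal L$ and $v^{-\Lambda(\mathbf c,d'_k)}b_{\mathbf c}D'_k\in b_{\mathbf c+d'_k}+v\mathcal L$.*

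Write $\mathbf c=\mathbf c'+\mathbf c''$ with supports in $[1,k]$ and $[k+1,\nu]$. Then
$$M(\mathbf c)=v^{-(\mathrm{wt}\,\mathbf c',\mathrm{wt}\,\mathbf c'')}M(\mathbf c')M(\mathbf c'').$$
By (d), $\Lambda(d_k,\mathbf c')$ depends only on $\mathrm{wt}(\mathbf c')$. So (b) and (c) give
$$v^{-\Lambda(d_k,\mathbf c)}D_kM(\mathbf c)\in M(\mathbf c+d_k)+v\mathcal L.$$
Now $b_{\mathbf c}\in M(\mathbf c)+\sum_{r\in\Gamma}v\mathbf Z[v]M(\mathbf c+r)$, and $\Lambda(d_k,r)\ge0$ for $r\in\Gamma$ by (d). This gives the first inclusion. The second is proved in the same way.

## A8

Fix a generic $m$. Define $K_d(\mathbf c,r)\in\mathbf N[v,v^{-1}]$ by
$$b_db_{\mathbf c}=\sum_{r\in\Gamma}K_d(\mathbf c,r)\,v^{\Lambda(d+r,\mathbf c)}\,b_{\mathbf c+d+r}.$$
Thus $K_d(\mathbf c,0)=1$. We say that a statement holds for *$j$-deep* $\mathbf c$ if it holds under the inequalities of 6(b) for some $C$. A fixed translation of $\mathbf c$ only changes $C$.

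(a) *Let $d\in\mathbf N^\nu$ and $|r|\le j$. For $j$-deep $\mathbf c$, the value of $K_d(\mathbf c,r)$ is a Laurent polynomial $K_d(r)$ independent of $\mathbf c$.*

We argue by induction on $j$, the case $j=0$ being clear. Associativity gives
$$\sum_{r'+r''=r}v^{\Lambda(d+r',d'+r'')}K_d(\mathbf c+d'+r'',r')K_{d'}(\mathbf c,r'')=\sum_{r'+r''=r}v^{\Lambda(d+r',d')}K_d(d',r')K_{d+d'+r'}(\mathbf c,r'').\tag{b}$$
Let $|r|=j>0$. By (b) and the induction hypothesis, the expression
$$v^{\Lambda(r,d')}K_d(\mathbf c+d',r)+v^{\Lambda(d,r)}K_{d'}(\mathbf c,r)-K_{d+d'}(\mathbf c,r)\tag{c}$$
is independent of $\mathbf c$ for $j$-deep $\mathbf c$.

Take $d=d_k$ and $d'=d'_k$. The third term is $0$ by A7(c). The first two terms have nonnegative coefficients, so the exponents of $v$ in them remain bounded. On the other hand, by A7(e) and A7(a),
$$v^{\Lambda(r,\mathbf c)}K_{d_k}(\mathbf c,r)\in v\mathbf N[v],\qquad v^{\Lambda(r,\mathbf c)}K_{d'_k}(\mathbf c,r)\in v^{-1}\mathbf N[v^{-1}].$$
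Hence, for $j$-deep $\mathbf c$,

(d) $K_{d_k}(\mathbf c,r)=0$ if $\Lambda(r,m)<0$, and $K_{d'_k}(\mathbf c,r)=0$ if $\Lambda(r,m)>0$.

The remaining term in (c) is then constant. So (a) holds for $d=d_k$. By (c), if (a) holds for two of $d,d',d+d'$, it holds for the third. Since the $d_k$ form a basis of $\mathbf Z^\nu$, it holds for all $d$.

Consider the algebra of series with multiplication $z^ez^{e'}=v^{\Lambda(e,e')}z^{e+e'}$, and set
$$\chi(b_d)=\sum_{r\in\Gamma}K_d(r)z^{d+r}.$$
By (b), $\chi$ is an algebra homomorphism. By A7(c), $\chi(\Delta_k)=z^{d_k+d'_k}$. Together with (d), this shows that at $v=1$ the series $\chi(D_k),\chi(D'_k)$ give the solution of $(*)$. Hence $\chi$ specializes to $\chi_m$, which proves 6(a).

Next we show that each $K_d(r)$ is invariant under $v\mapsto v^{-1}$. By A7(a), inverting $v$ in the coefficients $K_d(r)$ gives a second homomorphism. It has the same leading terms, the same values on the $\Delta_k$, and the same vanishing (d). The argument using (c) shows that these conditions determine the coefficients of depth $j$ from those of smaller depth. So the two homomorphisms coincide.

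To prove 6(b), we show by induction on $j$ that $K_{\mathbf c}(r)=0$ for $0<|r|\le j$ and $j$-deep $\mathbf c$. Let $|r|=j$. Apply $\chi$ to the expansion of $D_kb_{\mathbf c}$ and compare the coefficients of $z^{\mathbf c+d_k+r}$. By (a) and the induction hypothesis, we obtain
$$K_{\mathbf c+d_k}(r)=v^{\Lambda(d_k,r)}K_{\mathbf c}(r).$$
By A7(d) we can choose $k$ with $\Lambda(d_k,r)\ne0$. Both $K_{\mathbf c+d_k}(r)$ and $K_{\mathbf c}(r)$ are invariant under $v\mapsto v^{-1}$, so both are $0$. This proves 6(b).

## A9

We prove 7(a). We set $v=1$ and rescale $p$ as in A1.

Suppose first that $\chi_m(p)(z)<\infty$. By 6(a) and the relation $p^n\succeq b_a$, all the series $\chi_m(b_{\mathbf c})$ converge at $z$. The formula
$$b_{(n,\mathbf c)}(x)=\chi_m(b_{\mathbf c})(z)/\chi_m(p)(z)^n$$
defines a point $x\in X$. Since $\chi_m(b_{\mathbf c})(z)\ge z^{\mathbf c}$, we have
$$-H(m)\ge\ell_x(m)\ge\log\bigl(z^m/\chi_m(p)(z)\bigr).$$
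If the outer terms are equal, then $(x,m)\in\Sigma$, that is, $\mu(x)=m$. So it is enough to find $z$ such that $\chi_m(p)(z)/z^m\le e^{H(m)}$.

Let $Q=\sum Q_ez^e$ be a finite part of the series $\chi_m(p)$. By A8(a), for some $j$ and all $j$-deep $\mathbf c$,
$$p\,b_{\mathbf c}\succeq\sum_eQ_e\,b_{\mathbf c+e}.$$
Let $e\in\mathbf Z^\nu$ and $k\ge1$, and let $A$ be the coefficient of $z^e$ in $Q^k$. Assume that $e/k$ lies in a small neighbourhood of $m$, depending only on $Q$. Then $p^kb_{Ne}\succeq A\,b_{(N+1)e}$ for all large $N$. Hence

(a) $A\le e^{kH(e/k)}$.

Choose $n$ such that $nP$ has integral vertices. By 6(a), each $z^{\mathbf c}$ with $\mathbf c\in nP\cap\mathbf Z^\nu$ has coefficient $\ge1$ in $\chi_m(p)^n$. The same is true in $Q^n$ if $Q$ is large enough. Then

(b) $Q(z)/z^m\ge\max_{m'\in P}z^{m'-m}$.

Since $m$ is interior, the right hand side is a proper function on $\mathbf R_{>0}^\nu$. So $Q(z)/z^m$ has a minimum at some point $z_Q$.

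At this point, the probability distribution $e\mapsto Q_ez_Q^e/Q(z_Q)$ has mean $m$. By the law of large numbers, there are exponents $e^{(k)}$ with $e^{(k)}/k\to m$ whose mass in the $k$-fold convolution is at least $k^{-O(1)}$. From (a) and the continuity of $H$ we deduce
$$Q(z_Q)/z_Q^m\le e^{H(m)}.$$
By (b), the points $z_Q$ stay in a compact set as $Q$ increases to $\chi_m(p)$. Any limit point $z$ has the required property.

## A10

We conclude with type $A_2$ and the reduced expression $s_1s_2s_1$. At $u=y_1(a)y_2(b)y_1(c)$ we have
$$D_1=a+c,\qquad D'_1=b,\qquad D_2=ab,\qquad D_3=bc.$$
The only nontrivial identity in no.6 is $D_1D'_1=D_3(1+D^r)$, where $r=(-1,1,-1)$. We have $\Gamma=\mathbf Nr$ and $\Lambda(r,m)=2(m_3-m_1)$.

If $m_3>m_1$, then $A_1=z^r$ and $A'_1=0$. The chart $\chi_m$ is the chart $(a,b,c)$, with $(z_1,z_2,z_3)=(c,ab,b)$. If $m_3<m_1$, then $A_1=0$, and $\chi_m$ is the chart attached to $s_2s_1s_2$, up to a monomial change of variables. In this type, $\chi_m(b_{\mathbf c})=z^{\mathbf c}$ holds exactly for $\mathbf c$ in the closed half-space containing $m$. This is the description of the basis in [L21, A4].

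By 7(a), if $\lambda_1,\lambda_2>0$ and $m$ is an interior point of $P_\lambda$ with $m_3>m_1$, then $\mu^{-1}(m)$ is the point $(a,b,c)\in\mathbf R_{>0}^3$ at which
$$p(u)\,a^{-m_2}b^{-m_2-m_3}c^{-m_1}$$
is minimal. Thus in type $A_2$ the homeomorphism $\mu$ is obtained by gluing parts of the toric moment maps of the two charts.
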